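```latex
\documentclass[10pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{construction}{Construction}[section]

\title{Liouville Fillings for Branched Covers of\\ Arbitrary Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many contact manifolds, among them all overtwisted ones, do not bound a Liouville domain. It is natural to ask whether this failure can persist in all branched covers. This article shows that it never does. Every closed contact manifold, in any dimension, contains a contact submanifold of codimension two such that the cyclic covers of all orders $m\geq 2$ branched along it are Liouville fillable. Any Donaldson divisor of sufficiently large degree has this property. The main tool is a theorem that extends a prescribed contact divisor in the concave end of a Liouville cobordism to a symplectic hypersurface in the cobordism.
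\end{abstract}

\tableofcontents

\section{Introduction}

One of the basic questions about a closed contact manifold $(N,\xi)$ is whether it is the boundary of a Liouville domain. The answer is often negative, for instance whenever $\xi$ is overtwisted, see \cite{Nie06} and \cite{BEM15}. Passing to a finite cover does not help, because overtwisted discs lift. Branched covers are different. If $\pi:N\to\C$ cuts out a contact submanifold $Z$ of codimension two, then the cyclic cover
\[
N(\pi,m):=\{(y,w)\in N\times\C \;|\; w^m=\pi(y)\}
\]
carries a natural contact structure, see \cite{Gon87}, \cite{Gei97} and \cite{ON07}, and a disc that meets $Z$ need not lift to it. This leads to the following question: Does every closed contact manifold have a fillable branched cover? It is the contact counterpart of Eliashberg's question whether the obstructions to the existence of symplectic forms disappear in branched covers, cf.\ \cite{Eli15} and \cite{FP21}.

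The usual way to fill a branched cover is to start from a filling of $N$ in which $Z$ bounds a symplectic hypersurface. This is the mechanism behind the results on quasipositive links in \cite{HKP09}, and it is carried out for weak fillings in all dimensions in \cite{Giro20}. It says nothing if $N$ is not fillable. In dimension three, one can combine \cite{CH08} with \cite{HKM08} and obtain, by way of taut foliations, \emph{weakly} fillable cyclic covers of \emph{sufficiently large} order. In higher dimensions we know of no general result in the literature, even with ``fillable'' weakened to ``tight''.

Here the question is answered in all dimensions, with exact fillings and in the smallest possible degree. The following is a simplified statement. The precise results are Theorems \ref{ThmExt} and \ref{ThmMain} and Corollary \ref{CorOB} in Section \ref{SecMain}.

\begin{theorem}\label{ThmIntro}
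Let $(N,\xi)$ be a closed cooriented contact manifold of dimension $2n+1\geq3$. If $n=1$, assume that $N$ is connected.
\begin{enumerate}[a)]
\item There is a contact submanifold $Z=\pi^{-1}(0)$ of codimension two such that for every $m\geq2$ the branched cover $N(\pi,m)$ is the boundary of a connected Liouville domain.
\item $(N,\xi)$ is supported by an open book, with page $F$ and monodromy $\phi$, such that for every $m\geq 2$ the contact manifold of the open book $(F,\phi^m)$ is Liouville fillable.
\end{enumerate}
\end{theorem}

So no obstruction to Liouville, strong or weak fillability passes to all branched double covers. For $n\geq2$ the theorem can be applied to $N\sqcup N$, and it then shows that the covers even occur as boundary components of connected Liouville domains with disconnected boundary.

The word ``Liouville'' cannot be replaced by ``Weinstein''. For $n\geq2$, a Weinstein domain of dimension $2n+2$ is built from its boundary by attaching handles of index at least $3$. Every map from the boundary to $T^{2n+1}$ therefore extends over the domain and has degree zero. Hence no branched cover of the contact tori from \cite{Bou02} in these dimensions is Weinstein fillable.

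The proof begins with a single example. There is an overtwisted sphere $Y_0$ with an open book whose monodromy is a commutator. Branching along six parallel copies of the binding replaces the disc transverse to the binding by a surface of positive genus. The bundle of pages extends over that surface, and its total space fills the cover. The exchange of commutators for genus of the base is a familiar device from the theory of Lefschetz fibrations, see \cite{EKKOS02}. It was used to construct fillings in \cite{BV15} and \cite{LVW18}. Section \ref{SecCovers} sets up branched covers and Section \ref{SecModel} describes $Y_0$.

By \cite{EH02} and \cite{EM23} there is a Liouville cobordism $W$ from $Y_0$ to $N$. So it suffices to continue the branch locus through $W$ as a symplectic hypersurface. This is the main difficulty. In general $W$ has no Weinstein handle decomposition along which to proceed. Donaldson's construction \cite{Don96} does give symplectic hypersurfaces in $W$, but their boundaries become dense in $Y_0$ as the degree $k$ grows, and they have no apparent relation to the six copies of the binding.

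The solution is to interpolate between the two. Near the concave end, write the Liouville form as $e^t\alpha$. Let $\pi$ define the given branch locus and let $s_k$ be one of Donaldson's sections. The hypersurface used is
\[
\pi+\exp\bigl(k(e^t-1)\bigr)\,s_k=0.
\]
It passes from $\{\pi=0\}$ to $\{s_k=0\}$ within a layer of thickness $O(k^{-1}\log k)$. This is much less than the scale $k^{-1/2}$ on which $s_k$ varies. For that reason the interpolation is symplectic once $s_k$ is transverse to zero along the contact distributions of $Y_0$ and of the given branch locus. Sections with these properties are constructed in Section \ref{SecSections}, and the estimates are carried out in Section \ref{SecDetails}.

\section{Divisors and cyclic covers}\label{SecCovers}

Throughout, contact manifolds are closed, cooriented and of dimension $2n+1\geq3$. They are oriented by $\alpha\wedge(d\alpha)^n$. A \emph{Liouville cobordism} from $Y_-$ to $Y_+$ is a compact manifold $W$ with $\partial W=Y_-\sqcup Y_+$, together with a $1$-form $\lambda$ that has the following properties. The form $\omega:=d\lambda$ is symplectic, the Liouville vector field points inwards along $Y_-$ and outwards along $Y_+$, and $\lambda$ induces the given contact structures. A \emph{Liouville domain} is the case $Y_-=\emptyset$. Cobordisms with contactomorphic ends can be composed, after multiplying the lower Liouville form by a small constant and inserting a piece of the symplectisation. On $\C$ put $\sigma:=\frac12(x\,dy-y\,dx)$.

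\begin{defn}
A real linear map $\ell:V\to\C$ on a symplectic vector space $(V,\omega)$ of dimension $2r$ is called \emph{positive} if $\ell^*(dx\wedge dy)\wedge\omega^{r-1}$ is a positive multiple of $\omega^r$.
\end{defn}

Equivalently, $\ker\ell$ is a symplectic subspace of codimension two and $\ell$ preserves orientation on its symplectic complement. If $J$ is a compatible complex structure, then
\begin{equation}\label{EqPos}
\ell^*(dx\wedge dy)\wedge\omega^{r-1}=c_r\bigl(|\ell^{1,0}|^2-|\ell^{0,1}|^2\bigr)\,\omega^r
\end{equation}
with $c_r>0$. So $\ell$ is positive if and only if $|\ell^{1,0}|>|\ell^{0,1}|$.

\begin{defn}
A \emph{defining function} on a contact manifold $(Y,\xi)$ is a smooth function $\pi:Y\to\C$ such that $d\pi|_\xi$ is positive with respect to $d\alpha$ at every zero of $\pi$. Its zero set $Z$ is called a \emph{divisor}. It is a contact submanifold with contact structure $\xi_Z:=\xi\cap TZ$.

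A \emph{defining function} on a Liouville cobordism $W$ is a smooth function $f:W\to\C$ such that $df$ is positive at every zero and $f$ restricts to defining functions on $Y_\pm$.
\end{defn}

\begin{construction}
Let $\pi$ be a defining function on $Y$ and let $m\geq2$. Then
\[
Y(\pi,m):=\{(y,w)\in Y\times\C\;|\;w^m=\pi(y)\}
\]
is a closed manifold. The projection $q$ to $Y$ is a local diffeomorphism outside $\tilde Z:=Z\times\{0\}$, and we orient $Y(\pi,m)$ so that $q$ preserves orientation there. Along $\tilde Z$ the tangent space is $TZ\oplus\C$, and $\ker dq=\C$. Since $d\pi|_\xi$ is positive, the orientation there is the product of the contact orientation of $Z$ and the complex orientation.

Call a $1$-form $\beta$ on $Y(\pi,m)$ \emph{admissible} if $d\beta$ is positive on $\ker dq$ along $\tilde Z$. An example is $w^*\sigma$. For a defining function $f$ on a cobordism $W$, the manifold with boundary $W(f,m)$ is defined in the same way.
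\end{construction}

The next two lemmas are standard, cf.\ \cite{Gei97} and \cite{Giro20}. The proofs are short enough to include.

\begin{lemma}\label{LemCover}
Let $\alpha$ be a contact form on $Y$ and let $\beta$ be admissible. Then $\alpha_\varepsilon:=q^*\alpha+\varepsilon\beta$ is a contact form for all small $\varepsilon>0$. Up to contactomorphism, the resulting contact manifold is independent of $\alpha$, $\beta$ and $\varepsilon$, and it does not change under homotopies of $\pi$ through defining functions.
\end{lemma}
\begin{proof}
Write $\alpha_\varepsilon\wedge(d\alpha_\varepsilon)^n=A_0+\varepsilon A_1+O(\varepsilon^2)$. The form $A_0=q^*(\alpha\wedge(d\alpha)^n)$ is nonnegative and vanishes only on $\tilde Z$. Along $\tilde Z$ the map $dq$ has rank $2n-1$, so $q^*(d\alpha)^n=0$ and
\[
A_1=n\,q^*\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr)\wedge d\beta>0.
\]
Thus $A_1$ has a positive lower bound on a neighbourhood of $\tilde Z$, and $A_0$ has one on the complement. This proves the first claim, uniformly in compact families of data. The choices of $\alpha$ and $\beta$ form convex sets, and a path of defining functions gives a smooth family of covers. The second claim therefore follows from Gray's theorem.
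\end{proof}

From now on $Y(\pi,m)$ carries this contact structure.

\begin{lemma}\label{LemCob}
Let $f$ be a defining function on a Liouville cobordism $W$ from $Y_-$ to $Y_+$. Then $W(f,m)$ is a Liouville cobordism from $Y_-(f|_{Y_-},m)$ to $Y_+(f|_{Y_+},m)$. It is connected if $W$ is connected and $f$ has a zero.
\end{lemma}
\begin{proof}
Put $\lambda_\varepsilon:=q^*\lambda+\varepsilon w^*\sigma$. Then
\[
(d\lambda_\varepsilon)^{n+1}=q^*\omega^{n+1}+(n+1)\varepsilon\, q^*\omega^n\wedge w^*d\sigma+O(\varepsilon^2).
\]
The first term is positive outside $\{w=0\}$ and the second is positive along $\{w=0\}$. As above, $d\lambda_\varepsilon$ is symplectic for small $\varepsilon>0$. On the boundary, $\lambda_\varepsilon$ restricts to the contact forms of Lemma \ref{LemCover}, so the Liouville field is transverse to the boundary. Its direction can be read off away from $\{w=0\}$, where it converges to the lift of the Liouville field of $W$ as $\varepsilon\to0$.

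If $W$ is connected, then every component of $W(f,m)$ maps onto $W$. A zero of $f$ has only one preimage, so there is only one component.
\end{proof}

\begin{lemma}\label{LemAdapted}
Let $\pi$ be a defining function on $(Y,\xi)$ with divisor $Z$. There are a contact form $\alpha$, with Reeb field $R$, and a $t$-invariant compatible almost complex structure $J$ on $(\R\times Y,d(e^t\alpha))$ such that
\[
J\partial_t=R,\qquad J\xi=\xi,\qquad J\xi_Z=\xi_Z,\qquad \dbar\pi=0\ \text{ along }\R\times Z.
\]
Here $\pi$ is regarded as a function on $\R\times Y$ that is independent of $t$. The form $\alpha$ can be chosen arbitrarily small.
\end{lemma}
\begin{proof}
Start with any contact form $\alpha'$. Let $R_Z$ be the Reeb field of $\alpha'|_Z$ and let $\nu$ be the symplectic complement of $\xi_Z$ in $\xi|_Z$, so that $TY|_Z=TZ\oplus\nu$. Choose a function $a$ that vanishes on $Z$ and satisfies $da(v)=d\alpha'(R_Z,v)$ for $v\in\nu$. For any constant $c>0$, the form $\alpha:=ce^a\alpha'$ satisfies $d\alpha(R_Z,\cdot)=0$ on both $TZ$ and $\nu$. So its Reeb field is tangent to $Z$.

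Since $d\pi:\nu\to\C$ preserves orientation, the complex structure on $\nu$ that makes it complex linear is compatible with $d\alpha$. Add a compatible complex structure on $\xi_Z$, extend the sum to $\xi$, and put $J\partial_t:=R$. Along $\R\times Z$ the map $d\pi$ vanishes on the complex subbundle $\langle\partial_t,R\rangle\oplus\xi_Z$ and is complex linear on $\nu$.
\end{proof}

\section{Construction of transverse sections}\label{SecSections}

In this section, fix a compact exact symplectic manifold with boundary $(W,\omega=d\lambda)$ of dimension $2r$, a compatible almost complex structure $J$, and the metric $g:=\omega(\cdot,J\cdot)$. For each positive integer $k$, complex valued functions on $W$ are regarded as sections of the trivial line bundle with the unitary connection
\[
\nabla:=d-ik\lambda,
\]
whose curvature is $-ik\omega$. For such a section $s$, the complex linear and antilinear parts of $\nabla s$ are written $\partial s$ and $\dbar s$. The letters $C$ and $c$ denote positive constants that are independent of $k$ and may change from line to line.

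\begin{defn}
A sequence of sections $(s_k)$ is \emph{asymptotically holomorphic} if
\begin{equation}\label{EqAH}
|s_k|\leq C,\qquad|\nabla s_k|\leq Ck^{1/2},\qquad|\nabla^2s_k|\leq Ck,\qquad|\dbar s_k|\leq C.
\end{equation}
Let $Q\subseteq W$ be a compact submanifold and let $E\subseteq TW|_Q$ be a complex subbundle, possibly of rank zero. The sequence is \emph{$\eta$-transverse along $(Q,E)$} if for all large $k$
\begin{equation}\label{EqTr}
|s_k|+k^{-1/2}\bigl|\partial s_k|_E\bigr|\geq\eta\quad\text{on }Q.
\end{equation}
\end{defn}

The input needed from Donaldson's theory is the existence of peak sections, see \cite{Don96}, Proposition 11, and \cite{Aur00}, Lemmas 2 and 3. Their construction is local. So it applies here after $W$ has been enlarged by a collar.

\begin{lemma}\label{LemPeak}
Measure norms and the distance $d_k$ in the metric $kg$. For all large $k$ and all $x\in W$ there are sections $e_{x,0},\dots,e_{x,r}$ with the following properties, where $C$ is independent of $x$ and $k$.
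\begin{enumerate}[a)]
\item $|e_{x,j}|+|\nabla e_{x,j}|+|\nabla^2e_{x,j}|+k^{1/2}|\dbar e_{x,j}|\leq C\exp(-d_k(x,\cdot))$.
\item If $d_k(x,y)\leq1$, then the linear map
\[
\C^{r+1}\to\C\oplus\Lambda^{1,0}T_y^*W,\qquad (a_j)\mapsto\sum_ja_j\bigl(e_{x,j}(y),\partial e_{x,j}(y)\bigr)
\]
has an inverse of norm at most $C$.
\end{enumerate}
\end{lemma}

Here $e_{x,0}$ is the Gaussian peak section, which is bounded below on the unit ball, and $e_{x,j}=z_je_{x,0}$ for rescaled complex Darboux coordinates $z_1,\dots,z_r$ centred at $x$. Part b) follows from the identity $\partial(z_je_{x,0})=e_{x,0}\,\partial z_j+z_j\,\partial e_{x,0}$.

\begin{proposition}\label{PropTr}
Let $(Q_i,E_i)$ be finitely many pairs as above with
\[
\dim_\R Q_i\leq\operatorname{rank}_\R E_i+1.
\]
Let $(s^0_k)$ be asymptotically holomorphic and let $\delta>0$. Then there are $\eta>0$ and an asymptotically holomorphic sequence $(s_k)$ that is $\eta$-transverse along every $(Q_i,E_i)$ and satisfies
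\[
|s_k-s_k^0|+k^{-1/2}|\nabla(s_k-s^0_k)|\leq\delta.
\]
\end{proposition}

The case $(Q,E)=(W,TW)$ is Donaldson's theorem, and transversality along a contact distribution is due to \cite{IMP00} and \cite{Moh19}. Since several such conditions are needed at once, we give a proof. It uses the Lov\'asz local lemma in the following form, see \cite{AS}, Corollary 5.1.2. Suppose that finitely many events each have probability at most $p$, and that each is mutually independent of all but at most $\Delta$ of the others. If $3p(\Delta+1)\leq1$, then with positive probability none of them occurs.

\begin{proof}
Work in the metric $kg$ and drop the index $k$. For a section $s$ put
\[
T_i(s):=|s|+\bigl|\partial s|_{E_i}\bigr|,
\]
a function on $Q_i$. This is the left hand side of \eqref{EqTr}. Choose a maximal $1$-separated subset $\mathcal N\subseteq W$. The unit balls $B_x$, $x\in\mathcal N$, cover $W$, and any ball of radius $D\geq1$ contains at most $CD^{2r}$ points of $\mathcal N$. Consider
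\[
s:=s^0+\delta'\sum_{x\in\mathcal N}\sum_{j=0}^ra_{x,j}\,e_{x,j},
\]
where the $a_{x,j}$ are independent and uniformly distributed in the unit disc. By Lemma \ref{LemPeak} a), the bounds \eqref{EqAH} hold for all values of the coefficients. So does the required bound on $s-s^0$, once $\delta'>0$ is fixed small enough. The constants below may depend on $\delta'$, but not on $k$, $D$ or $\eta$.

Let $D\geq1$ and $0<\eta\leq1$. For $x\in\mathcal N$, define $s^x$ in the same way as $s$, but summing only over the points of $\mathcal N$ within distance $D$ of $x$. Then
\begin{equation}\label{EqTail}
|T_i(s)-T_i(s^x)|\leq Ce^{-D/2}\quad\text{on }Q_i\cap B_x.
\end{equation}
Let $\mathcal A_x$ be the event that $T_i(s^x)<2\eta$ somewhere on $Q_i\cap B_x$, for some $i$.

Fix $y\in Q_i\cap B_x$ and fix all coefficients except $a_{x,0},\dots,a_{x,r}$. The pair $(s^x(y),\partial s^x(y)|_{E_i})$ is an affine function of these coefficients, with values in a space of real dimension $2+\operatorname{rank}_\R E_i$. By Lemma \ref{LemPeak} b), its linear part has a uniformly bounded right inverse. Hence, for every $\tau>0$,
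\[
\mathbb P\bigl(T_i(s^x)(y)<\tau\bigr)\leq C\tau^{2+\operatorname{rank}_\R E_i}.
\]
The function $T_i(s^x)$ has a uniformly bounded Lipschitz constant, and $Q_i\cap B_x$ has an $\eta$-dense subset with at most $C\eta^{-\dim Q_i}$ points. Applying the last estimate at these points, with $\tau$ a fixed multiple of $\eta$, gives
\[
\mathbb P(\mathcal A_x)\leq C\sum_i\eta^{\,2+\operatorname{rank}_\R E_i-\dim Q_i}\leq C\eta.
\]

The event $\mathcal A_x$ is mutually independent of the events $\mathcal A_{x'}$ with $d_k(x,x')>2D$, because they involve disjoint sets of coefficients. There are at most $CD^{2r}$ remaining events. Now put $\eta:=D^{-2r-1}$. For $D$ large, independently of $k$, the local lemma applies and the right hand side of \eqref{EqTail} is at most $\eta$. So there are coefficients for which no $\mathcal A_x$ occurs, and for these $T_i(s)\geq\eta$ on every $Q_i$.
\end{proof}

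\section{Bundles of pages and an overtwisted sphere}\label{SecModel}

Let $\Sigma$ be the plumbing of two copies of $D^*S^n$, that is, the $A_2$ Milnor fibre. Let $(\hat\Sigma,\lambda_\Sigma)$ be its completion and $X$ the Liouville field. Fix a smooth proper function $\rho:\hat\Sigma\to[0,\infty)$ that vanishes on $\Sigma$ and, outside $\Sigma$, is a function of the radial coordinate with $d\rho(X)>0$. Let $G$ be the group of symplectomorphisms of $\hat\Sigma$ that are supported in the interior of $\Sigma$.

The Dehn twists $\tau_1,\tau_2\in G$ in the two core spheres satisfy $\tau_1\tau_2\tau_1=\tau_2\tau_1\tau_2$ in $\pi_0G$, see \cite{KS02}. With $h:=\tau_1\tau_2$ this says that $\tau_2=h\tau_1h^{-1}$. Hence
\begin{equation}\label{EqComm}
\psi:=\tau_1^{-1}\tau_2=\tau_1^{-1}h\tau_1h^{-1}\quad\text{is a commutator in }\pi_0G.
\end{equation}

On the total space of a smooth $\hat\Sigma$-bundle with structure group $G$, the function $\rho$ is well defined, and the region $\{\rho>0\}$ is canonically a product.

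\begin{defn}
A \emph{fibre form} on such a bundle is a $1$-form $\Lambda$ on the total space that equals $\lambda_\Sigma$ on $\{\rho>0\}$ and whose differential restricts to the symplectic form on every fibre.
\end{defn}

Fibre forms exist in local trivialisations and can be patched by a partition of unity on the base.

\begin{construction}\label{ConModel}
Choose a fibre form $\Lambda$ on the mapping torus of $\psi$. Pull both back by $\arg:\C\setminus\{0\}\to S^1$, and call the resulting bundle $\mathcal E\to\C\setminus\{0\}$. Let $z=re^{i\theta}$ be the coordinate on the base. The product region $\{\rho>0\}$ extends over $z=0$, so
\[
Y_0:=\{\rho+|z|^2=1\}\subseteq\mathcal E\cup\bigl(\C\times(\hat\Sigma\setminus\Sigma)\bigr)
\]
is a closed manifold. Put
\[
\alpha_K:=(\Lambda+Kz^*\sigma)|_{Y_0}.
\]
Where $\rho>0$ this is a contact form for all $K>0$, since the Liouville field $X+\frac r2\partial_r$ is transverse to $Y_0$. Where $\rho=0$ it equals $\Lambda+\frac K2d\theta$, which is a contact form for large $K$. By Gray's theorem the contact structure does not depend on the large constant $K$, up to isotopy. It is supported by the open book with binding $\{z=0\}$ and fibration $\theta$, whose page is $\Sigma$ and whose monodromy is $\psi$.

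Finally, define
\[
\pi_0:=z^6-4^{-6}:Y_0\to\C.
\]
The region $\{|z|<1\}$ of $Y_0$ is the product of $\partial\Sigma$ and a disc. There $\alpha_K=b(|z|^2)\,\alpha_{\partial\Sigma}+Kz^*\sigma$, with $\alpha_{\partial\Sigma}:=\lambda_\Sigma|_{\partial\Sigma}$, $b>0$ and $b'<0$. Both $\alpha_K\wedge(d\alpha_K)^n$ and $\alpha_K\wedge(d\alpha_K)^{n-1}\wedge z^*d\sigma$ are positive multiples of $\alpha_{\partial\Sigma}\wedge(d\alpha_{\partial\Sigma})^{n-1}\wedge z^*d\sigma$. So $dz$ is positive on the contact hyperplanes. The zeros of $z^6-4^{-6}$ are simple, hence $\pi_0$ is a defining function for every large $K$. Its divisor consists of six parallel copies of the binding.
\end{construction}

\begin{lemma}\label{LemOT}
$Y_0$ is overtwisted.
\end{lemma}
\begin{proof}
The open book $(\Sigma,\tau_1^{-1}\tau_2)$ is the negative stabilisation, along a cotangent fibre, of the open book $(D^*S^n,\tau_2)$ of the standard sphere. A contact structure supported by a negatively stabilised open book is overtwisted. This is classical for $n=1$, and it is part of Theorem 1.1 in \cite{CMP19} for $n\geq2$.
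\end{proof}

\section{Donaldson divisors and the main theorems}\label{SecMain}

\begin{defn}\label{DefDon}
Let $(N,\xi)$ be a contact manifold with a contact form $\alpha_N$. Equip $[-1,0]\times N$ with the Liouville form $e^t\alpha_N$ and with a compatible almost complex structure that preserves $\xi$ along $\{0\}\times N$. A \emph{Donaldson sequence} $(\pi_k)$ on $N$ is the restriction to $\{0\}\times N$ of an asymptotically holomorphic sequence on $[-1,0]\times N$ that is $\eta$-transverse along $(\{0\}\times N,\xi)$ for some $\eta>0$.
\end{defn}

Donaldson sequences exist by Proposition \ref{PropTr}. At a zero of a section, $d$ and $\nabla$ agree. So \eqref{EqPos}, \eqref{EqAH} and \eqref{EqTr} show that $\pi_k$ is a defining function for large $k$. Its divisor is called a \emph{Donaldson divisor} of degree $k$. This is the construction of contact submanifolds from \cite{IMP00}, in the form given to it in \cite{Moh19}.

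\subsection{The results in full}

The first result extends a given divisor across a cobordism. For transverse links in dimension three, relative symplectic cobordisms of this kind were constructed by other means in \cite{EG22}.

\begin{theorem}\label{ThmExt}
Let $(W,\lambda)$ be a Liouville cobordism from $Y$ to $N$. Let $\pi$ be any defining function on $Y$ and let $(\pi_k)$ be a Donaldson sequence on $N$. After multiplying $\lambda$ by a constant and attaching pieces of the symplectisations to the two ends, the following holds for all large $k$: There is a defining function $f$ on $W$ such that $f|_Y=\pi$ and $f|_N$ is homotopic to $\pi_k$ through defining functions.
\end{theorem}

The second result is the precise form of Theorem \ref{ThmIntro} a).

\begin{theorem}\label{ThmMain}
Let $(N,\xi)$ be a nonempty closed contact manifold of dimension $2n+1\geq3$, connected if $n=1$. Let $(\pi_k)$ be a Donaldson sequence on $N$. Then there is a $k_0$ such that for all $k\geq k_0$ and all $m\geq2$, the contact manifold $N(\pi_k,m)$ is the boundary of a connected Liouville domain.
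\end{theorem}

The number $k_0$ does not depend on $m$. The proof gives no explicit value for it.

\begin{corollary}\label{CorOB}
In the situation of Theorem \ref{ThmMain}, for large $k$ the map $\arg\pi_k$ is an open book supporting $\xi$. If $F$ is its page and $\phi$ its monodromy, then $(F,\phi^m)$ supports a Liouville fillable contact structure for every $m\geq2$.
\end{corollary}

\subsection{The proof of Theorem \ref{ThmMain} in outline}\label{SubsecOutline}

The argument has four steps. The statements used in the first three are proved in Section \ref{SecDetails}.

\begin{enumerate}[Step 1)]
\item For every $m\geq2$, the cover $Y_0(\pi_0,m)$ of the overtwisted sphere from Construction \ref{ConModel} bounds a connected Liouville domain $X_m$. This is Lemma \ref{LemFill}.
\item There is a connected Liouville cobordism $W$ from $Y_0$ to $N$. This is Lemma \ref{LemW}.
\item By Theorem \ref{ThmExt}, for all large $k$ the function $\pi_0$ extends to a defining function $f$ on $W$ whose restriction to $N$ is homotopic to $\pi_k$ through defining functions. This step does not involve $m$.
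\item By Lemmas \ref{LemCover} and \ref{LemCob}, $W(f,m)$ is a connected Liouville cobordism from $Y_0(\pi_0,m)$ to $N(\pi_k,m)$. Attaching $X_m$ to its concave end gives the required Liouville domain.
\end{enumerate}

\section{Details of the proofs}\label{SecDetails}

\subsection{Filling the covers of the overtwisted sphere}

\begin{lemma}\label{LemFill}
For every $m\geq2$, the contact manifold $Y_0(\pi_0,m)$ bounds a connected Liouville domain.
\end{lemma}
\begin{proof}
Consider the smooth affine curve $\hat S:=\{(z,w)\;|\;w^m=z^6-4^{-6}\}$ and the compact surface $S:=\hat S\cap\{|z|\leq1\}$. The surface $S$ is connected, has Euler characteristic $m-6(m-1)$, and has $l:=\gcd(m,6)$ boundary components. So its genus is
\[
\tfrac12(5m-4-l)\geq2m-2\geq m.
\]

Pull $\mathcal E$ and $\Lambda$ back to $\hat S\cap\{|z|\geq\frac12\}$, which is a union of $l$ annuli. The monodromy around each of them is $\psi^{m/l}$. By \eqref{EqComm}, the product $\psi^m$ of these monodromies is a product of $m$ commutators in $\pi_0G$. Since $S$ has genus at least $m$, the bundle extends to a bundle $\mathcal E'\to\hat S$ with structure group $G$.

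Choose small disjoint discs in $\{|z|<\frac12\}$ around the six points $\{w=0\}$, and trivialise $\mathcal E'$ over them. Extend the pullback of $\Lambda$ to a fibre form $\Lambda'$ that equals $\lambda_\Sigma$ over these discs. Let $\beta$ be a $1$-form on $\hat S$ that is supported in the discs and has $d\beta>0$ at their centres. Define
\[
X_m:=\{\rho+|z|^2\leq1\}\subseteq\mathcal E',\qquad \lambda':=\Lambda'+Kz^*\sigma+\varepsilon\beta.
\]
Then $X_m$ is a compact connected manifold with boundary.

Outside the discs, $z^*d\sigma$ is an area form on the base, and
\[
(d\lambda')^{n+1}=(d\Lambda')^{n+1}+(n+1)K\,z^*d\sigma\wedge(d\Lambda')^n.
\]
This is positive on the corresponding part of $X_m$ if $K$ is large. Fix such a $K$. For small $\varepsilon>0$, the form $Kz^*d\sigma+\varepsilon\,d\beta$ is an area form on the discs, and over them $d\lambda'$ is a product symplectic form. So $d\lambda'$ is symplectic on $X_m$.

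Over $\{|z|<1\}$, the boundary $\partial X_m$ lies in the product region $\{\rho>0\}$. Over $\{|z|\geq\frac12\}$, the bundle and the fibre form are pulled back from $\mathcal E$. Hence
\[
\partial X_m=Y_0(\pi_0,m)\quad\text{and}\quad\lambda'|_{\partial X_m}=q^*\alpha_K+\varepsilon\beta.
\]
The form $\beta$ is admissible, so for small $\varepsilon$ this is the contact form of Lemma \ref{LemCover}. The Gray argument given there also shows that enlarging $K$ has not changed the contact manifold. The Liouville field is therefore transverse to the connected hypersurface $\partial X_m$. It points outwards, because over $\{\frac12<|z|<1\}$ it is the lift of $X+\frac r2\partial_r$.
\end{proof}

\subsection{Existence of the cobordism}

Two existence theorems are used.
\begin{itemize}
\item From any closed connected overtwisted contact $3$-manifold there is a Stein cobordism to any closed connected contact $3$-manifold, see \cite{EH02}.
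\item Let $W$ be a compact connected cobordism of dimension $2n+2\geq6$ between nonempty contact manifolds, and suppose that the negative end is overtwisted. Suppose also that $TW$ has a complex structure that restricts to $\C\oplus\xi_\pm$ on the two ends. Then $W$ carries the structure of a Liouville cobordism between the given contact manifolds, see \cite{EM23}, Theorem 1.1.
\end{itemize}

\begin{lemma}\label{LemW}
For $N$ as in Theorem \ref{ThmMain}, there is a connected Liouville cobordism from $Y_0$ to $N$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemOT} and the two theorems above, it remains to find an almost complex cobordism when $n\geq2$. The complex bordism groups vanish in odd degrees, see \cite{Mil60}. So there is a stably complex cobordism $W$ from $Y_0$ to $N$, and we make it connected by taking connected sums. The space $\mathrm U/\mathrm U(n+1)$ is $(2n+2)$-connected. Hence the stable complex tangent bundle comes from a complex bundle $E$ of rank $n+1$ that extends $\C\oplus\xi_\pm$.

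As oriented real bundles, $E$ and $TW$ are stably isomorphic relative to $\partial W$. The only obstruction to destabilising the isomorphism lies in
\[
H^{2n+2}\bigl(W,\partial W;\pi_{2n+2}(\mathrm{SO}/\mathrm{SO}(2n+2))\bigr)\cong\Z,
\]
and it is half the difference of the relative Euler numbers. A connected sum with a stably framed $S^1\times S^{2n+1}$ or $S^2\times S^{2n}$ changes the Euler number of $TW$ by $-2$ or $+2$ and leaves that of $E$ unchanged. So the obstruction can be removed.
\end{proof}

\subsection{Extension of divisors across a cobordism}

\begin{proof}[Proof of Theorem \ref{ThmExt}]
Let $Z:=\pi^{-1}(0)$ and write $\xi$ for the contact structure on $Y$. Rescale $\lambda$ and attach a piece of the symplectisation at the convex end, so that $W$ ends in the collar $[-1,0]\times N$ of Definition \ref{DefDon}. Take $\alpha$ from Lemma \ref{LemAdapted}, small enough that after attaching a piece at the concave end, $W$ begins with a collar
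\[
\bigl([-2,2]\times Y,\ e^t\alpha\bigr).
\]
Choose a compatible $J$ on $W$ that agrees with the given almost complex structures on both collars.

\emph{The sections.} Multiply the sequence that defines $(\pi_k)$ by a fixed cutoff function, equal to $1$ near $N$, and extend it by zero. This gives an asymptotically holomorphic sequence $(s_k^0)$ on $W$. Apply Proposition \ref{PropTr} to it and to the three pairs
\begin{equation}\label{EqPairs}
(W,TW),\qquad(\{0\}\times Y,\xi),\qquad(\{0\}\times Z,\xi_Z).
\end{equation}
The result is a sequence $s=s_k$ that is $\eta$-transverse along all three. If $\delta$ is small, then the sections on the segment from $s^0_k$ to $s_k$ remain uniformly transverse along the contact distribution of $N$. So for large $k$, the restriction $s|_N$ is homotopic to $\pi_k$ through defining functions.

\emph{The function.} On $[-2,2]\times Y$ put
\[
u:=\exp\bigl(k(e^t-1)\bigr),
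\]
and extend $u$ to a positive function on $W$. Fix cutoff functions $\chi_\pm(t)$ such that $\chi_+=1$ for $t\leq1$, $\chi_+=0$ for $t\geq\frac32$, $\chi_-=0$ for $t\leq-\frac32$, and $\chi_-=1$ for $t\geq-1$. Extend $\chi_+$ by $0$ and $\chi_-$ by $1$, and define
\[
f:=\chi_+\pi+\chi_-us.
\]
Then $f=\pi$ on the concave boundary and $f=us$ on $N$. Both boundary conditions therefore hold. It remains to show that, for large $k$, the map $df$ is positive at every zero of $f$.

The form $\gamma:=e^t(dt+i\alpha)$ is complex linear and vanishes on $\xi$. On the collar, $ds=\nabla s+iks\,e^t\alpha$ and $du=ku\,e^tdt$. Hence
\begin{equation}\label{EqKey}
d(us)=u\,(\nabla s+ks\gamma).
\end{equation}
In particular the large term $ks\gamma$ does not contribute to the antilinear part. For the functions $f$ and $\pi$, the symbol $\dbar$ refers to the ordinary differential. We distinguish three regions.

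\emph{Region I: the part of the collar where $u\leq k^{-2}$.} Here $f-\pi=\chi_-us$. By \eqref{EqKey} and \eqref{EqAH}, this function has $C^1$-norm at most $C/k$. So the zeros of $f$ lie within distance $C/k$ of $[-2,2]\times Z$, along which $d\pi$ is positive. Positivity is an open condition, so it also holds for $df$ at these zeros when $k$ is large.

\emph{Region II: the part of the collar where $u\geq k^2$, and the rest of $W$.} Here $f=u(s+s')$ with $s':=\chi_+\pi/u$. We have $|s'|\leq Ck^{-2}$ and $|\nabla s'|\leq Ck^{-1}$. At a zero of $f$ this gives $|s|\leq Ck^{-2}$, so $|\partial s|\geq\frac12\eta k^{1/2}$ by transversality along the first pair in \eqref{EqPairs}. Moreover $df=u\nabla(s+s')$ there, and $|\dbar s|\leq C$. So $df$ is positive by \eqref{EqPos}.

\emph{Region III: the part of the collar where $k^{-2}\leq u\leq k^2$.} Here $|t|\leq3k^{-1}\log k$ and $f=\pi+us$. Let $(t,y)$ be a zero of $f$. Then
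\begin{equation}\label{EqZero}
|\pi(y)|=u|s|\qquad\text{and}\qquad df=d\pi+u(\nabla s+ks\gamma).
\end{equation}
The form $\dbar\pi$ vanishes along $\R\times Z$, and $\pi$ vanishes transversely. So $|\dbar\pi|\leq C|\pi|$ on the collar. Together with \eqref{EqZero} and \eqref{EqAH} this gives
\[
|\dbar f|\leq|\dbar\pi|+u|\dbar s|\leq Cu.
\]
By \eqref{EqPos} it is therefore enough to prove, for large $k$, that
\begin{equation}\label{EqGoal}
|df|\geq c\,u\,k^{1/2}.
\end{equation}
There are three cases.

\begin{enumerate}[a)]
\item Suppose $|s|\geq k^{-1/4}$. Since $\pi$ is independent of $t$,
\[
|df(\partial_t)|=u\,|\nabla_{\partial_t}s+ke^ts|\geq u\bigl(\tfrac12k^{3/4}-Ck^{1/2}\bigr),
\]
which implies \eqref{EqGoal}.

\item Suppose $|s|<k^{-1/4}$ and $u\geq k^{-1/3}$. By \eqref{EqAH}, the quantity $|s|+k^{-1/2}\bigl|\partial s|_\xi\bigr|$ changes by at most $Ck^{1/2}|t|=o(1)$ between $(0,y)$ and $(t,y)$. Transversality along the second pair in \eqref{EqPairs} therefore gives $\bigl|\nabla s|_\xi\bigr|\geq ck^{1/2}$ at $(t,y)$. Now $\gamma|_\xi=0$ and $|d\pi|\leq C\leq Cuk^{1/3}$. Hence
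\[
\bigl|df|_\xi\bigr|\geq u\bigl(ck^{1/2}-Ck^{1/3}\bigr),
\]
which implies \eqref{EqGoal}.

\item Suppose $|s|<k^{-1/4}$ and $u<k^{-1/3}$. By \eqref{EqZero}, there is a point $y_0\in Z$ with
\[
\dist(y,y_0)\leq C|\pi(y)|\leq Cuk^{-1/4}\leq Ck^{-7/12}.
\]
So $(t,y)$ is at distance $o(k^{-1/2})$ from $(0,y_0)$, and $|s(0,y_0)|=o(1)$. If $n=1$, then $\xi_Z=0$ and this contradicts transversality along the third pair in \eqref{EqPairs}, so the case does not occur. If $n\geq2$, that transversality yields a unit vector $v_0\in\xi_Z$ at $(0,y_0)$ with $|\nabla_{v_0}s|\geq ck^{1/2}$.

Transport $v_0$ along a shortest path from $y_0$ to $y$, using a fixed metric connection on $\xi$. Then translate it in the $t$-direction to obtain a vector $v\in\xi$ at $(t,y)$. Since $d\pi(v_0)=0$ and $\pi$ is independent of $t$,
\[
|d\pi(v)|\leq C\dist(y,y_0)\leq Cu.
\]
By \eqref{EqAH}, $|\nabla_vs|\geq ck^{1/2}-o(k^{1/2})$. As $\gamma(v)=0$, we obtain
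\[
|df(v)|\geq u\bigl(ck^{1/2}-o(k^{1/2})-C\bigr),
\]
which again implies \eqref{EqGoal}.
\end{enumerate}
All these estimates are uniform in the zero under consideration. So $f$ is a defining function for all large $k$.
\end{proof}

\subsection{Completion of the proofs}

The three statements used in Subsection \ref{SubsecOutline} have now been established. This proves Theorem \ref{ThmMain}, and with it Theorem \ref{ThmIntro} a). Theorem \ref{ThmIntro} b) is contained in Corollary \ref{CorOB}.

\begin{proof}[Proof of Corollary \ref{CorOB}]
The first assertion is the theorem of Giroux and Mohsen, see \cite{Gir02}. We check that it applies to Definition \ref{DefDon}. Write $\alpha$ for $\alpha_N$, $R$ for its Reeb field, and $s=re^{i\theta}$ for $\pi_k$. The open book $\theta$ supports $\xi$, with $\alpha/r$ inducing an ideal Liouville form on each page as in \cite{Gir20}, provided that
\[
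r^{n+2}\,d\theta\wedge\bigl(d(\alpha/r)\bigr)^n=r^2d\theta\wedge(d\alpha)^n+n\,r\,dr\wedge d\theta\wedge\alpha\wedge(d\alpha)^{n-1}
\]
extends to a positive volume form on $N$. We have $ds(R)=\nabla_Rs+iks$. So by \eqref{EqPos}, the right hand side is $\alpha\wedge(d\alpha)^n$ times the function
\[
k|s|^2+\operatorname{Im}(\overline s\,\nabla_Rs)+nc_n\Bigl(\bigl|\partial s|_\xi\bigr|^2-\bigl|\dbar s|_\xi\bigr|^2\Bigr).
\]
By \eqref{EqAH} and \eqref{EqTr} this is at least $ck-Ck^{1/2}$, which is positive for large $k$.

On $N(\pi_k,m)$, the map $\arg w$ is an open book with page $F$ and monodromy $\phi^m$. Let $\alpha'$ be a contact form adapted to the open book on $N$. The form $w^*\sigma$ restricts to zero on the pages and on the binding of $\arg w$. So the contact form $q^*\alpha'+\varepsilon w^*\sigma$ is adapted to this open book. Hence $(F,\phi^m)$ supports the contact structure of $N(\pi_k,m)$, which is Liouville fillable by Theorem \ref{ThmMain}.
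\end{proof}

\begin{thebibliography}{EKKOS02}
\bibitem[AS16]{AS} N.~Alon and J.~Spencer. \emph{The probabilistic method}. Wiley, fourth edition, 2016.
\bibitem[Aur00]{Aur00} D.~Auroux. Symplectic 4-manifolds as branched coverings of $\mathbb{CP}^2$. \emph{Invent. Math.} 139, 2000.
\bibitem[BEM15]{BEM15} M.~S.~Borman, Y.~Eliashberg and E.~Murphy. Existence and classification of overtwisted contact structures in all dimensions. \emph{Acta Math.} 215, 2015.
\bibitem[Bou02]{Bou02} F.~Bourgeois. Odd dimensional tori are contact manifolds. \emph{Int. Math. Res. Not.}, 2002.
\bibitem[BV15]{BV15} R.~\.I.~Baykur and J.~Van Horn-Morris. Families of contact 3-manifolds with arbitrarily large Stein fillings. \emph{J. Differential Geom.} 101, 2015.
\bibitem[CH08]{CH08} V.~Colin and K.~Honda. Stabilizing the monodromy of an open book decomposition. \emph{Geom. Dedicata} 132, 2008.
\bibitem[CMP19]{CMP19} R.~Casals, E.~Murphy and F.~Presas. Geometric criteria for overtwistedness. \emph{J. Amer. Math. Soc.} 32, 2019.
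\bibitem[Don96]{Don96} S.~K.~Donaldson. Symplectic submanifolds and almost-complex geometry. \emph{J. Differential Geom.} 44, 1996.
\bibitem[EG22]{EG22} J.~Etnyre and M.~Golla. Symplectic hats. \emph{J. Topol.} 15, 2022.
\bibitem[EH02]{EH02} J.~Etnyre and K.~Honda. On symplectic cobordisms. \emph{Math. Ann.} 323, 2002.
\bibitem[EKKOS02]{EKKOS02} H.~Endo, M.~Korkmaz, D.~Kotschick, B.~Ozbagci and A.~Stipsicz. Commutators, Lefschetz fibrations and the signatures of surface bundles. \emph{Topology} 41, 2002.
\bibitem[Eli15]{Eli15} Y.~Eliashberg. Recent advances in symplectic flexibility. \emph{Bull. Amer. Math. Soc.} 52, 2015.
\bibitem[EM23]{EM23} Y.~Eliashberg and E.~Murphy. Making cobordisms symplectic. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem[FP21]{FP21} J.~Fine and D.~Panov. Symplectic domination. \emph{Bull. Lond. Math. Soc.} 53, 2021.
\bibitem[Gei97]{Gei97} H.~Geiges. Constructions of contact manifolds. \emph{Math. Proc. Cambridge Philos. Soc.} 121, 1997.
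\bibitem[Gir02]{Gir02} E.~Giroux. G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures. In \emph{Proceedings of the ICM (Beijing, 2002)}, Vol.~II.
\bibitem[Gir20]{Gir20} E.~Giroux. Ideal Liouville domains, a cool gadget. \emph{J. Symplectic Geom.} 18, 2020.
\bibitem[Giro20]{Giro20} F.~Gironella. On some examples and constructions of contact manifolds. \emph{Math. Ann.} 376, 2020.
\bibitem[Gon87]{Gon87} J.~Gonzalo. Branched covers and contact structures. \emph{Proc. Amer. Math. Soc.} 101, 1987.
\bibitem[HKM08]{HKM08} K.~Honda, W.~Kazez and G.~Mati\'c. Right-veering diffeomorphisms of compact surfaces with boundary II. \emph{Geom. Topol.} 12, 2008.
\bibitem[HKP09]{HKP09} S.~Harvey, K.~Kawamuro and O.~Plamenevskaya. On transverse knots and branched covers. \emph{Int. Math. Res. Not.}, 2009.
\bibitem[IMP00]{IMP00} A.~Ibort, D.~Mart\'{\i}nez-Torres and F.~Presas. On the construction of contact submanifolds with prescribed topology. \emph{J. Differential Geom.} 56, 2000.
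\bibitem[KS02]{KS02} M.~Khovanov and P.~Seidel. Quivers, Floer cohomology, and braid group actions. \emph{J. Amer. Math. Soc.} 15, 2002.
\bibitem[LVW18]{LVW18} S.~Lisi, J.~Van Horn-Morris and C.~Wendl. On symplectic fillings of spinal open book decompositions I: Geometric constructions. Preprint, 2018.
\bibitem[Mil60]{Mil60} J.~Milnor. On the cobordism ring $\Omega^*$ and a complex analogue, I. \emph{Amer. J. Math.} 82, 1960.
\bibitem[Moh19]{Moh19} J.-P.~Mohsen. Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces. \emph{Ann. Fac. Sci. Toulouse Math.} 28, 2019.
\bibitem[Nie06]{Nie06} K.~Niederkr\"uger. The plastikstufe -- a generalization of the overtwisted disk to higher dimensions. \emph{Algebr. Geom. Topol.} 6, 2006.
\bibitem[\"ON07]{ON07} F.~\"Ozt\"urk and K.~Niederkr\"uger. Brieskorn manifolds as contact branched covers of spheres. \emph{Period. Math. Hungar.} 54, 2007.
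\end{th
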